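# Graphs of large chromatic number in which every path spans a 3-colourable subgraph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erdős and Hajnal asked whether every graph of sufficiently large chromatic number contains an odd cycle whose vertices span a subgraph of large chromatic number. Gyárfás made the weaker conjecture that a graph in which every path spans a 3-colourable subgraph has bounded chromatic number. We disprove the conjecture, and so answer the question negatively. For all $k$ and $\ell$ we construct a graph of chromatic number greater than $k$ in which the subgraph spanned by any path or cycle has a homomorphism to $C_{2\ell+1}$.

## 1. Introduction

Graphs are finite and simple. A subgraph $H$ of $G$ *spans* the induced subgraph $G[V(H)]$. The following problem is recorded by Gyárfás [8] and is Problem 640 in Bloom's list of Erdős problems [3].

**Problem (Erdős and Hajnal).** Is there, for every $k$, a number $f(k)$ such that every graph of chromatic number at least $f(k)$ has an odd cycle spanning a subgraph of chromatic number at least $k$?

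The case $k=3$ is trivial. In 1997 Gyárfás proposed a weakening of the case $k=4$.

**Conjecture (Gyárfás [8]).** There is a constant $K$, perhaps $K=4$, such that every graph in which each path spans a 3-colourable subgraph is $K$-colourable.

### Previous results

Let $\pi(G)$ be the largest chromatic number spanned by a path of $G$.

- Randerath and Schiermeyer [12] proved that $\chi(G)=O(\pi(G)\log N)$ for $N$-vertex graphs.
- Critical graphs of Gallai give $\pi(G)=3$ and $\chi(G)=4$; see [4].
- Cameron and Clow [4] constructed, for every $p$, a graph with $\pi(G)\le p$ and $\chi(G)\ge\lfloor 3p/2\rfloor-1$.
- Chen [5] showed in 2026 that the chromatic number of an $N$-vertex graph can exceed the largest chromatic number spanned by an odd cycle by $N^{1/6-o(1)}$. In those examples the ratio of the two quantities tends to 1.

To my knowledge, no graph with $\pi(G)=3$ and $\chi(G)\ge5$ was known, nor any superlinear lower bound on $f$. There are graphs of large chromatic number whose subgraphs of bounded maximum degree are 3-colourable [10]. That property does not control $\pi$, since a path can span a subgraph of large maximum degree.

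### The new result

Write $\operatorname{comp}(H)$ for the number of components of $H$.

**Theorem 1.** For all positive integers $k,\ell,\Delta$ there is a graph $G$ with $\chi(G)>k$ and the following property. If a subgraph $H$ of $G$ satisfies
$$\operatorname{comp}(H-S)\le(|S|+2)^{\Delta}\qquad\text{for all }S\subseteq V(H),\tag{1}$$
then $G[V(H)]$ has a homomorphism to $C_{2\ell+1}$. In particular, $G[V(H)]$ is 3-colourable.

Paths and cycles satisfy (1), so we obtain the following.

**Corollary 2.** There are graphs of arbitrarily large chromatic number in which every path and every cycle spans a 3-colourable subgraph. Thus Gyárfás's conjecture is false, and $f(k)$ does not exist for any $k\ge4$.

The number 3 is optimal, since every non-bipartite graph contains an odd cycle.

Condition (1) also holds whenever $\operatorname{comp}(H-S)\le\max\{1,\Delta|S|\}$ for all $S$. It therefore covers all trees of maximum degree at most $\Delta$ and all $(1/\Delta)$-tough graphs. Large chromatic number forces highly connected subgraphs of large chromatic number [1]. By Theorem 1, it does not force even a 4-chromatic subgraph of any fixed positive toughness.

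### Method and sources

Our construction bears a resemblance to the scheme that Ma and Ning [9] use to 3-colour graphs with two odd cycle lengths. They colour a core, the subgraph spanned by an odd cycle, and extend this one colouring separately to each component of the remainder. We arrange that extension from a core succeeds for any small family of components but fails for the family of all components. A path can enter only few components, since it must pass through the core to move between them. Chen [5] uses this last observation, with a union bound, for a single core with cliques attached.

A single core cannot give an unbounded gap, so we use a tree of cores. Vertices are circle-valued functions on a finite set $\Omega$, and each point of $\Omega$ proposes a 3-colouring by evaluation. Each node of the tree invalidates a tiny fraction of the points. A path meets so few nodes that some point survives.

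For the lower bound, we decode an arbitrary $k$-colouring into short lists of partial descriptions of points. We then follow a branch that invalidates the points correlated with these lists.

The decoding is adapted from my recollection of OpenAI's hardness proof for independent sets in 3-colourable graphs [11]. I credit to that work the combination of Lipschitz functions on tori, junta approximation, gradually introduced layers of noise, and a Ramsey alignment of lists. No statement from it is used here. The junta phenomenon for Lipschitz functions on tori is due to Austin [2], and we prove the version we need.

Apart from Ramsey's theorem and Hoeffding's inequality, we use only the following result. The *total influence* of $F:\{0,1\}^N\to\{0,1\}$ is $\sum_i\Pr[F(y)\ne F(y^{(i)})]$, where $y$ is uniform and $y^{(i)}$ is $y$ with bit $i$ flipped.

**Friedgut's junta theorem [6].** For all $K,\varepsilon>0$ there is $d$ such that every $F:\{0,1\}^N\to\{0,1\}$ of total influence at most $K$ differs on at most an $\varepsilon$-fraction of inputs from a Boolean function of at most $d$ of the bits. The number $d$ does not depend on $N$.

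## 2. Three lemmas

Let $\mathbb T=\mathbb R/\mathbb Z$. For $\alpha\in\mathbb T$, let $\langle\alpha\rangle\in[0,1)$ be its representative and $\|\alpha\|$ its distance from $0$. For a finite set $Y$, give $\mathbb T^Y$ the uniform probability measure and the metric
$$\|h-h'\|_\infty=\max_{y\in Y}\|h(y)-h'(y)\|.$$
All Lipschitz conditions refer to this metric. We write $h+\frac12$ for the result of adding $\frac12$ to every coordinate, and $h+s\mathbf 1_E$ for the result of adding $s$ to the coordinates in $E$.

For continuous $f:\mathbb T^Y\to\mathbb R$ and $a\in Y$, define
$$\operatorname{Inf}_a(f)=\mathbb E\,|f(u+s\mathbf 1_{\{a\}})-f(u)|,$$
where $u\in\mathbb T^Y$ and $s\in[0,1)$ are independent and uniform.

**Lemma 3.** Let $f:\mathbb T^Y\to\mathbb R$ be 1-Lipschitz. Let $(E_i)$ be a finite family of subsets of $Y$ that covers each point at most $b$ times. Let $\xi$ be a random element of $\mathbb T^Y$ whose law is invariant under adding $s\mathbf 1_{E_i}$, for all $i$ and all real $s$. Then, for every real $s$,
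$$\sum_i\mathbb E\,|f(\xi+s\mathbf 1_{E_i})-f(\xi)|\le b|s|.$$
In particular, $\sum_{a\in Y}\operatorname{Inf}_a(f)\le1$.

*Proof.* Convolution with smooth probability densities approximates $f$ uniformly by smooth 1-Lipschitz functions. So we may assume that $f$ is smooth. Then $\sum_y|\partial_yf|\le1$ everywhere. Integrating along the segment from $\xi$ to $\xi+s\mathbf 1_{E_i}$ and using invariance gives
$$\mathbb E\,|f(\xi+s\mathbf 1_{E_i})-f(\xi)|\le|s|\sum_{y\in E_i}\mathbb E\,|\partial_yf(\xi)|.$$
Now sum over $i$. For the last assertion, take the $E_i$ to be the singletons and $\xi$ to be uniform. ∎

The next lemma extracts a short list of coordinates from a colouring of a grid. The list is chosen before the function $f$, which will be essential.

**Lemma 4.** Let $k\ge1$, let $Q\ge2$ be a power of two, and let $\Gamma=\{0,\frac1Q,\dots,\frac{Q-1}Q\}\subseteq\mathbb T$. There is a positive integer $d=d(k,Q)$ with the following property.

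For every finite nonempty set $P$ and every map $\varphi:\Gamma^P\to[k]$, there are $c\in[k]$ and $J\subseteq P$ with $|J|\le d$ such that
$$\sum_{a\in J}\operatorname{Inf}_a(f)\ge\frac1{kQ}$$
for every 1-Lipschitz $f:\mathbb T^P\to[0,\frac12]$ that vanishes on $\varphi^{-1}(c)$ and satisfies $f(u)+f(u+\frac12)\ge8/Q$ for all $u$.

*Proof.* Put $\rho=1/Q$. Let $C=\varphi^{-1}(c)$ be a largest colour class, and let $h(u)$ be the distance from $u$ to $C$. Partition $\mathbb T^P$ into the boxes $y+[0,\rho)^P$, for $y\in\Gamma^P$. Let $\bar h(y)$ be the average of $h$ on the box of $y$. Then $|h(u)-\bar h(y)|\le\rho$ throughout that box.

Identify $\Gamma^P$ with a Boolean cube by writing each coordinate in binary. Flipping the $i$th digit of coordinate $a$ translates a box by $\pm2^{-i}\mathbf 1_{\{a\}}$. Hence, by Lemma 3,
$$\sum_{a,i}\mathbb E_y|\bar h(y^{(a,i)})-\bar h(y)|\le\sum_{i}\sum_{\pm}\sum_a\mathbb E_u|h(u\pm2^{-i}\mathbf 1_{\{a\}})-h(u)|\le\sum_{i\ge1}2\cdot2^{-i}=2.$$
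A uniform threshold $\tau\in[\rho,2\rho]$ separates two given reals with probability at most their distance divided by $\rho$. So for some such $\tau$, the indicator of $\{\bar h\le\tau\}$ has total influence at most $2/\rho$.

Let $A$ be the union of the boxes with $\bar h\le\tau$. It contains the box of every point of $C$, so its measure is at least $1/k$. Also $h\le3\rho$ on $A$. By Friedgut's theorem there is a set $A'\subseteq\mathbb T^P$ such that $A\triangle A'$ has measure at most $\rho/k$, and membership in $A'$ depends only on a set $J\subseteq P$ of at most $d(k,Q)$ coordinates.

Now let $f$ be as in the statement. Since $f\le h$, we have $f\le3\rho$ on $A$, and therefore $f\ge5\rho$ on $A+\frac12$. Thus
$$\mathbb E\big[f\cdot(\mathbf 1_{A+1/2}-\mathbf 1_A)\big]\ge2\rho/k.$$
Put $\psi=\mathbf 1_{A'+1/2}-\mathbf 1_{A'}$. As $0\le f\le\frac12$, it follows that $\mathbb E[f\psi]\ge\rho/k$.

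The function $\psi$ has mean zero, satisfies $|\psi|\le1$, and depends only on the coordinates in $J$. Obtain $u'$ from a uniform $u$ by resampling these coordinates. Then $u'$ is independent of $\psi(u)$, so $\mathbb E[f(u')\psi(u)]=0$. Resampling the coordinates one at a time gives
$$\rho/k\le\mathbb E\big[(f(u)-f(u'))\psi(u)\big]\le\mathbb E|f(u)-f(u')|\le\sum_{a\in J}\operatorname{Inf}_a(f).\qquad∎$$

The third lemma is combinatorial. A *word* is an element $t\in\{0,1,\dots,m\}^r$, and its support is $\operatorname{supp}t=\{j:t_j>0\}$. A word is *full* if some entry equals $m$. For full words, write $t\prec t'$ if $\max\operatorname{supp}t<\min\operatorname{supp}t'$. A word $t$ *covers* $t^\circ$ if $t^\circ$ is obtained from $t$ by lowering one entry by 1.

**Lemma 5.** For all positive integers $m,D$ there is $r$ with the following property. Suppose each full word $t\in\{0,\dots,m\}^r$ has a label $\lambda(t)$, from an arbitrary set, and $\lambda(t)\ne\lambda(t')$ whenever $t\prec t'$. Then some word is covered by more than $D$ full words with pairwise distinct labels.

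*Proof.* Put $b_i=(mD)^{m-i}$ for $0\le i\le m$. Let $s=b_0+\dots+b_m$ and $q=s-b_0$. A *pattern* is a sequence of length $q$ with exactly $b_i$ entries equal to $i$, for each $1\le i\le m$. For a $q$-set $S\subseteq[r]$ and a pattern $\alpha$, let $\lambda(S,\alpha)$ be the label of the full word with support $S$ whose nonzero entries read $\alpha$.

If $r$ is large enough, there is a set $R\subseteq[r]$ of size $2s$ with the following homogeneity property. For $q$-sets $S,S'\subseteq R$, whether $\lambda(S,\alpha)=\lambda(S',\beta)$ depends only on $\alpha$, $\beta$ and the order type of $(S,S')$. To find $R$, apply Ramsey's theorem successively for $p=q,\dots,2q$. Colour each $p$-set $U$ by recording which of these equalities hold for the pairs with $S\cup S'=U$, indexed by their positions in $U$. The number of colours depends only on $m$ and $D$.

Let $B$ consist of the first, third, fifth, … elements of $R$, so that $|B|=s$. Let $\mathcal W$ be the set of words supported in $B$ that have exactly $b_i$ entries equal to $i$ on $B$, for each $0\le i\le m$.

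*Claim. For each label $a$ used on $\mathcal W$, there is $j(a)\in B$ lying in the support of every word of $\mathcal W$ labelled $a$.*

Write $a=\lambda(S,\alpha)$ with $S\subseteq B$. The function $\lambda(\cdot,\alpha)$ is not constant on the $q$-subsets of $R$, since it differs on the first $q$ and the last $q$ elements. Any $q$-subset can be moved to the first $q$ elements by changing one element at a time while preserving the order. So there are an index $p$ and two $q$-subsets, differing only in their $p$th smallest element, on which $\lambda(\cdot,\alpha)$ differs. By homogeneity it differs on every such pair of subsets of $R$.

Let $j(a)$ be the $p$th smallest element of $S$. Suppose that $\lambda(S',\beta)=a$, with $S'\subseteq B$ and $j(a)\notin S'$. Form $S^+$ from $S$ by replacing $j(a)$ with its successor in $R$, which is not in $B$. Then $(S^+,S')$ and $(S,S')$ have the same order type. Hence $\lambda(S^+,\alpha)=\lambda(S',\beta)=\lambda(S,\alpha)$, contrary to the choice of $p$. This proves the claim.

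For each $t\in\mathcal W$, mark the position $j(\lambda(t))$. The marked entry is positive, so for some $i\in[m]$ it equals $i$ in at least $|\mathcal W|/m$ words. Lower the marked entry of each of these words by 1. The resulting words have, on $B$, one fewer entry $i$ and one more entry $i-1$. The total number of words supported in $B$ with these multiplicities is
$$|\mathcal W|\,\frac{b_i}{b_{i-1}+1}<\frac{|\mathcal W|}{mD}.$$
So some word $t^\circ$ arises from more than $D$ words of $\mathcal W$. These words have distinct marked positions, and hence distinct labels. ∎

## 3. The construction

### Parameters

Fix $k,\ell,\Delta$, and choose constants in the following order.

1. Put $\eta=1/(4\ell+2)$, and let $Q$ be a power of two with $8/Q\le\eta$. Take $\Gamma$ and $d$ from Lemma 4.
2. Put $\gamma=1/(k^2Qd)$, $m=4/\gamma$ and $D=2/\gamma$. Take $r$ from Lemma 5.
3. Put $W=(m+1)^r$, $\varepsilon=\gamma/(4W^2)$, $M=2d/\varepsilon$ and $P=[M]^r$.

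Finally, let $n$ be a sufficiently large integer. Asymptotic notation refers to $n\to\infty$, with implied constants depending only on $k,\ell,\Delta$. For $j\in[r]$, put
$$n_j=n^{4^j},\qquad N_j=n_1\cdots n_j,\qquad\delta_j=e^{-\sqrt{n_j}},$$
and let $N_0=1$. Since $N_{j-1}\le n_j^{1/3}$, we have
$$N_{j-1}\log n=o(\sqrt{n_j}).\tag{2}$$

### Points and functions

Let $\Omega_j=[M]^{n_j}$ and $\Omega=\Omega_1\times\dots\times\Omega_r$. A point $x=(x_1,\dots,x_r)\in\Omega$ is a sequence of $r$ strings. Let $V_j=[n_1]\times\dots\times[n_j]$ and $V=V_r$. Each $v\in V$ reads one entry of each string:
$$p_v:\Omega\to P,\qquad p_v(x)=(x_1(v_1),\dots,x_r(v_r)).$$

For an array $z_j\in\mathbb T^{V_j\times P}$ and $v\in V$, define $\theta_j[z_j,v]:\Omega\to\mathbb T$ by
$$\theta_j[z_j,v](x)=\sum_{v'\in V_j}z_j\big(v',\,p_{(v',v_{j+1},\dots,v_r)}(x)\big).$$
Three properties are immediate from the definition.

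- **(T1)** The function $\theta_j[z_j,v]$ does not depend on $v_1,\dots,v_j$.
- **(T2)** For $i>j$, its value at $x$ depends on the string $x_i$ only through the entry $x_i(v_i)$.
- **(T3)** Adding $u\in\mathbb T^P$ to row $(v_1,\dots,v_j)$ of $z_j$ adds $u\circ p_v$ to $\theta_j[z_j,v]$.

Let $Z_j$ be the finite set of arrays whose entries are multiples of $1/(nN_j)$. Then $\log|Z_j|=O(N_j\log n)$. Rounding an arbitrary array down to $Z_j$, entry by entry, changes $\theta_j$ by at most $1/n$ at every point.

Put $Z=Z_1\times\dots\times Z_r$. For a word $t$, for $z\in Z$ and for $v\in V$, define $g[t,z,v]:\Omega\to\mathbb T$ by
$$g[t,z,v](x)=\sum_{j=1}^r\frac{t_j}{m}\big\langle\theta_j[z_j,v](x)\big\rangle\pmod 1.$$
The $j$th summand vanishes if $t_j=0$, and equals $\theta_j[z_j,v](x)$ in $\mathbb T$ if $t_j=m$. Moreover,
$$\|g[t,z,v]-g[t^\circ,z,v]\|_\infty\le1/m\qquad\text{if $t$ covers $t^\circ$.}\tag{3}$$

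For $0\le j\le r$, let
$$\mathcal F_j=\big\{g[t,z,v]+u\circ p_v:\ \operatorname{supp}t\subseteq[j],\ z\in Z,\ v\in V,\ u\in\Gamma^P\big\}.$$
Only $z_1,\dots,z_j$ matter here, so
$$|\mathcal F_j|\le W\,N_r\,Q^{|P|}\prod_{i\le j}|Z_i|=\exp\big(O(N_j\log n)\big).\tag{4}$$
By (T2), each function in $\mathcal F_j$ depends on at most one entry of each string $x_i$ with $i>j$.

### The graph

A *node of depth $j$*, for $0\le j\le r$, is a sequence $\sigma=(X_1,\dots,X_j)$ with
$$X_i\subseteq\Omega_i,\qquad|X_i|\ge(1-\delta_i)|\Omega_i|\qquad(1\le i\le j).$$
The nodes form a finite rooted tree under the prefix order. Each node has a nonempty set of *surviving points*
$$X(\sigma)=X_1\times\dots\times X_j\times\Omega_{j+1}\times\dots\times\Omega_r.$$

The vertices of $G$ are the pairs $(\sigma,h)$, where $\sigma$ is a node of some depth $j$ and $h\in\mathcal F_j$. When $\sigma$ is a prefix of $\tau$, possibly equal to $\tau$, join $(\sigma,h)$ and $(\tau,h')$ if
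$$\big\|h(x)-h'(x)-\tfrac12\big\|\le\eta\qquad\text{for all }x\in X(\tau).\tag{5}$$
There are no other edges. Since $\eta<\frac12$, there are no loops.

Theorem 1 follows from Propositions 6 and 7 below.

## 4. Colouring the span of a path

**Proposition 6.** For $n$ sufficiently large, every subgraph $H$ of $G$ satisfying (1) spans a graph with a homomorphism to $C_{2\ell+1}$.

*Proof.* Call a node $\sigma$ *active* if $H$ has a vertex $(\tau,h)$ with $\sigma$ a prefix of $\tau$. Let $A_j$ be the number of active nodes of depth $j$, so $A_0\le1$. For $j\ge1$, let $S_j$ be the set of vertices of $H$ at nodes of depth less than $j$.

No edge of $G$ joins the subtrees rooted at two distinct nodes of depth $j$. Therefore
$$A_j\le\operatorname{comp}(H-S_j)\le\Big(2+\sum_{i<j}A_i|\mathcal F_i|\Big)^{\Delta}.$$
By (4) and induction, $A_j\le\exp(O(N_{j-1}\log n))$, uniformly in $H$. By (2), we have $A_j\delta_j<1$ for all $j\in[r]$ once $n$ is large.

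Hence we can choose $x_j\in\Omega_j$ lying in the last entry $X_j$ of every active node of depth $j$. Prefixes of active nodes are active, so $x=(x_1,\dots,x_r)$ belongs to $X(\tau)$ for every active node $\tau$.

Put $L=2\ell+1$, and map each vertex $(\sigma,h)$ of $H$ to $\lfloor L\langle h(x)\rangle\rfloor\in\mathbb Z/L\mathbb Z$. If two vertices $(\sigma,h)$ and $(\tau,h')$ of $H$ are adjacent in $G$, then (5) gives
$$\langle h(x)-h'(x)\rangle\in\Big[\frac{\ell}{L},\frac{\ell+1}{L}\Big].$$
Their images therefore differ by $\ell$ or $\ell+1$, that is, by $\pm\ell$ modulo $L$. Since $\gcd(\ell,L)=1$, the pairs with difference $\pm\ell$ form a cycle of length $L$. ∎

## 5. The chromatic number

**Proposition 7.** For $n$ sufficiently large, $\chi(G)>k$.

*Proof.* Suppose that $G$ has a proper colouring with colours in $[k]$.

### Step 1. Choosing a branch

We choose $X_1,\dots,X_r$ in turn, and write $\sigma_j=(X_1,\dots,X_j)$.

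Once $\sigma_j$ has been chosen, we define lists for all full words $t$ with $\max\operatorname{supp}t=j$. Given $z\in Z$ and $v\in V$, colour each $u\in\Gamma^P$ with the colour of the vertex
$$\big(\sigma_j,\ g[t,z,v]+u\circ p_v\big).$$
Apply Lemma 4, using a fixed choice of output for each map $\Gamma^P\to[k]$. This gives a colour $c(t,z,v)$ and a list $J(t,z,v)\subseteq P$ of size at most $d$. Both depend on $z$ only through $z_1,\dots,z_j$.

Now suppose that $\sigma_{i-1}$ has been chosen. Let $J_i(t,z,v)\subseteq[M]$ be the set of $i$th coordinates of the members of $J(t,z,v)$. For $y\in[n_i]$, let $v^y$ be $v$ with its $i$th coordinate replaced by $y$. Define $X_i$ to be the set of strings $x_i\in\Omega_i$ such that
$$\big|\{y\in[n_i]:x_i(y)\in J_i(t,z,v^y)\}\big|\le\varepsilon n_i\tag{6}$$
for all full words $t$ with $\operatorname{supp}t\subseteq[i-1]$, all $z\in Z$ and all $v\in V$.

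We check that $\sigma_i$ is a node. The number of distinct conditions (6) is at most
$$WN_r\prod_{j<i}|Z_j|=\exp\big(O(N_{i-1}\log n)\big).$$
For a uniform $x_i$, the left side of (6) counts $n_i$ independent events, each of probability at most $d/M=\varepsilon/2$. By Hoeffding's inequality, each condition fails with probability at most $\exp(-\varepsilon^2n_i/2)$. By (2) and a union bound, $X_i$ omits at most a $\delta_i$-fraction of $\Omega_i$ when $n$ is large.

This completes the choice of the branch. It depends only on the colouring of $G$, since (6) treats all $t,z,v$ simultaneously.

### Step 2. Distances to the colour classes

Put $X=X(\sigma_r)$. We regard functions on $\Omega$ as elements of $\mathbb T^X$ by restriction. For $c\in[k]$, let $I_c\subseteq\mathbb T^X$ consist of the restrictions of all $h$ such that $(\sigma_j,h)$ is a vertex of colour $c$ for some $j$. Let $f_c:\mathbb T^X\to[0,\frac12]$ be the distance to $I_c$, with $f_c\equiv\frac12$ if $I_c$ is empty. Each $f_c$ is 1-Lipschitz. We claim that
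$$f_c(h)+f_c(h+\tfrac12)>\eta\qquad\text{for all }h\in\mathbb T^X.\tag{7}$$

Otherwise there are vertices $(\sigma_i,h_1)$ and $(\sigma_j,h_2)$ of colour $c$, with $i\le j$, such that $\|h_1(x)-h_2(x)-\frac12\|\le\eta$ for all $x\in X$. We show that this inequality extends to $X(\sigma_j)$.

Let $x\in X(\sigma_j)$. For each $j'>j$, the functions $h_1$ and $h_2$ together depend on at most two entries of the string $x_{j'}$. The strings agreeing with $x_{j'}$ in these entries have density at least $M^{-2}>\delta_{j'}$, so one of them lies in $X_{j'}$. Replacing each $x_{j'}$ by such a string gives a point of $X$ at which $h_1$ and $h_2$ take the same values as at $x$.

So (5) holds, and two vertices of colour $c$ are adjacent. This contradiction proves (7).

### Step 3. Weights

For $h\in\mathbb T^X$, $v\in V$ and $a\in P$, define
$$w_a(h,v)=\frac1k\sum_{c=1}^k\operatorname{Inf}_a\big(u\mapsto f_c(h+u\circ p_v)\big).$$
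Each function of $u$ in this sum is 1-Lipschitz on $\mathbb T^P$. The weights have three properties.

- **(W1)** $\sum_{a\in P}w_a(h,v)\le1$.
- **(W2)** $|w_a(h,v)-w_a(h',v)|\le2\|h-h'\|_\infty$.
- **(W3)** For every full word $t$ and all $z,v$, some $a\in J(t,z,v)$ has $w_a(g[t,z,v],v)\ge\gamma$.

Property (W1) follows from Lemma 3, and (W2) holds because each $f_c$ is 1-Lipschitz.

For (W3), let $c=c(t,z,v)$. The function $u\mapsto f_c(g[t,z,v]+u\circ p_v)$ vanishes at every $u\in\Gamma^P$ that received colour $c$ in Step 1. By (7) and $\eta\ge8/Q$, it satisfies the other hypotheses of Lemma 4. Hence
$$\sum_{a\in J(t,z,v)}w_a(g[t,z,v],v)\ge\frac1{k^2Q}=d\gamma.$$
Since $|J(t,z,v)|\le d$, property (W3) follows.

### Step 4. Earlier lists have little weight for later words

Let $t\prec t'$ be full words, and choose $z\in Z$ and $v\in V$ uniformly and independently. We claim that
$$\mathbb E\sum_{a\in J(t,z,v)}w_a\big(g[t',z,v],v\big)\le\varepsilon+\frac{2d}{n}.\tag{8}$$

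Let $i=\min\operatorname{supp}t'$, and choose $j\ge i$ with $t'_j=m$. Condition on all coordinates of $v$ except $v_i$, and on all arrays of $z$ except $z_j$. As before, write $v^y$ for the vector with $v_i=y$.

Since $\operatorname{supp}t\subseteq[i-1]$, the lists $J^y:=J(t,z,v^y)$ do not depend on $z_j$, so they are now fixed. Since $\operatorname{supp}t'\subseteq\{i,\dots,r\}$, property (T1) gives
$$g[t',z,v^y]=h_0+\theta_j[z_j,v],$$
where $h_0$ is a fixed function and neither summand depends on $y$.

Generate $z_j$ by rounding down a uniform array $z^*\in\mathbb T^{V_j\times P}$, and put
$$\xi=h_0+\theta_j[z^*,v]\in\mathbb T^X.$$
Then $\|\xi-g[t',z,v^y]\|_\infty\le1/n$ for every $y$. By (T1) and (T3), the law of this one random function $\xi$ is invariant under adding $u\circ p_{v^y}$, for every $y\in[n_i]$ and every $u\in\mathbb T^P$.

Let $E_{y,a}=\{x\in X:p_{v^y}(x)=a\}$. Then $s\mathbf 1_{E_{y,a}}=(s\mathbf 1_{\{a\}})\circ p_{v^y}$ on $X$, so the law of $\xi$ is invariant under adding $s\mathbf 1_{E_{y,a}}$. Invariance also gives
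$$\mathbb E_\xi\,w_a(\xi,v^y)=\frac1k\sum_{c=1}^k\mathbb E_{\xi,s}\big|f_c(\xi+s\mathbf 1_{E_{y,a}})-f_c(\xi)\big|,$$
where $s$ is uniform in $[0,1)$.

Consider the family of sets $E_{y,a}$ with $y\in[n_i]$ and $a\in J^y$. For each $y$, a point $x\in X$ lies in at most one of these sets, and does so only if $x_i(y)\in J_i(t,z,v^y)$. By (6), the family covers each point of $X$ at most $\varepsilon n_i$ times. Lemma 3, applied to each $f_c$, yields
$$\frac1{n_i}\sum_{y\in[n_i]}\sum_{a\in J^y}\mathbb E_\xi\,w_a(\xi,v^y)\le\varepsilon.$$
By (W2), replacing $\xi$ with $g[t',z,v^y]$ changes the left side by at most $2d/n$. Averaging over the conditioning proves (8).

### Step 5. The contradiction

Take $n\ge2d/\varepsilon$, and sum (8) over the at most $W^2$ pairs $t\prec t'$. The total expectation is at most $2\varepsilon W^2=\gamma/2$. All weights are nonnegative, so we can fix $z$ and $v$ such that
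$$w_a(g[t',z,v],v)<\gamma\qquad\text{whenever }t\prec t'\text{ and }a\in J(t,z,v).\tag{9}$$

By (W3), we can give each full word $t$ a label $\lambda(t)\in J(t,z,v)$ with
$$w_{\lambda(t)}(g[t,z,v],v)\ge\gamma.$$
By (9), $\lambda(t)\ne\lambda(t')$ whenever $t\prec t'$. Lemma 5 therefore gives a word $t^\circ$ covered by more than $D$ full words with distinct labels. For each of these labels $a$, (3) and (W2) give
$$w_a(g[t^\circ,z,v],v)\ge\gamma-\frac2m=\frac\gamma2.$$
Hence
$$\sum_{a\in P}w_a(g[t^\circ,z,v],v)>\frac{D\gamma}{2}=1,$$
contradicting (W1). This proves Proposition 7, and with it Theorem 1. ∎

## 6. Concluding remarks

The disjoint union of our graphs over all $k$ is a countable, locally finite graph of infinite chromatic number in which every path spans a 3-colourable subgraph.

The use of Ramsey's theorem makes our graphs very large. The maximum chromatic number of an $N$-vertex graph with $\pi(G)\le3$ tends to infinity by Theorem 1, and is $O(\log N)$ by [12]. Its order of growth remains open. Determining it would be a quantitative version of Gyárfás's question [7, 8].
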